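\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{xspace,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true, allcolors=teal]{hyperref}
\usepackage[ruled,linesnumbered,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\alg}{\mathsf{ALG}}
\newcommand{\Ranking}{\textsc{Ranking}\xspace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\reg}{\mathrm{reg}}

\title{When Can Online Bipartite Matching Beat $1-1/e$?\\ OCS Meets Ranking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We ask which assumptions on the input allow an online bipartite matching algorithm to beat the ratio $1-1/e$.
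Such assumptions have been studied one at a time, and often only for fractional matchings, whose guarantees online rounding does not preserve.
We show that integrality is never the obstacle.
If a fractional algorithm is $(1-1/e+\gamma)$-competitive on an \emph{arbitrary} class of vertex-weighted instances, then a randomized integral algorithm is $(1-1/e+\gamma^{O(1)})$-competitive on the same class.
A polynomial loss in $\gamma$ is unavoidable.

The proof rests on a strengthening of the theorem of Karp, Vazirani and Vazirani.
On every unweighted graph, \Ranking exceeds $(1-1/e)\opt$ by a constant times the sum of the cubes of its edge probabilities.
This also settles the question for every class of unweighted graphs closed under subgraphs: $1-1/e$ can be beaten if and only if the regular graphs in the class have bounded degree, and in that case \Ranking beats it.
\end{abstract}

\section{Introduction}

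Online bipartite matching, introduced by Karp, Vazirani and Vazirani~\cite{KVV90}, is the basic model of online allocation, with internet advertising as its main application.
A set $S$ of \emph{servers} is known in advance.
The \emph{requests} $R$ arrive one at a time with their edges, and each must be matched or discarded on arrival.
Karp et al.\ showed that \Ranking has competitive ratio $1-1/e$.
No algorithm does better, even if it may split requests fractionally.
Much later work therefore looks for restrictions on the input that remove this barrier.

\paragraph{Restricted Graphs.}
Naor and Wajc~\cite{NW18} considered $(k,d)$-bounded graphs, where servers have degree at least $k$ and requests have degree at most $d$.
Cohen and Wajc~\cite{CW18} showed that the optimal ratio on $d$-regular graphs tends to $1$ as $d$ grows.
Feng, Li, Wu and Zhou~\cite{FLWZ25} compared \Ranking with Online Correlated Selection (OCS) on $(d,d)$-bounded graphs and obtained a ratio of at least $0.835$ for every $d\ge2$.
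They closed by asking which weaker assumptions still allow a ratio above $1-1/e$.
That question is the subject of this paper.

Each known positive answer has its own algorithm and analysis, and several concern fractional matchings or large capacities~\cite{BJN07,CP23,FN21}.
On restricted inputs this distinction matters.
When requests have degree at most two, the optimal ratio is $0.75$ for fractional algorithms but about $0.7178$ for integral ones~\cite{BCH25}.
It is thus conceivable that an assumption helps fractional algorithms and leaves integral ones at $1-1/e$.

\paragraph{Ranking.}
\Ranking is integral and $(1-1/e)$-competitive on all inputs, also with server weights~\cite{AGKM11}.
Our analysis starts from the randomized primal-dual proof of Devanur, Jain and Kleinberg~\cite{DJK13}.
However, \Ranking has no way to use what is known about the input.
On regular graphs of large degree, for example, its ratio stays bounded away from $1$~\cite{CW18,FLWZ25}.

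\paragraph{Online Correlated Selection.}
OCS~\cite{FHTZ22} can use such knowledge, since it rounds any given fractional matching online.
The multiway semi-OCS of Gao et al.~\cite{GHH21} keeps about $0.813$ of the fractional value.
This certifies a ratio above $1-1/e$ only when the fractional ratio exceeds about $0.78$.
Better rounding factors cannot close the gap.
On $2$-regular graphs no online rounding keeps more than $7/8$ of the value (see~\cite[Appendix D]{FLWZ25}), so a multiplicative guarantee cannot reach fractional ratios below $\frac87(1-1/e)\approx0.722$.

\subsection{Our Contribution}

Throughout, let $\Gamma=1-1/e$.

Our first result describes the instances on which \Ranking is close to its worst case (Theorem~\ref{thm:ranking}).
Let $p_{sr}$ be the probability that \Ranking matches request $r$ to server $s$.
On every unweighted instance,
\begin{equation}\label{eq:intro}
\E[\alg]\ \ge\ \Gamma\cdot\opt+\frac1{750}\sum_{(s,r)\in E}p_{sr}^3 .
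\end{equation}
The exponent $3$ cannot be lowered, and a similar inequality holds with server weights.

Our second and main result is a black-box reduction (Theorem~\ref{thm:transfer}).
From any fractional online algorithm and any $\gamma>0$ we build an integral one.
It achieves $\Gamma+\Omega(\gamma^{20})$ on every instance where the fractional algorithm achieves $\Gamma+\gamma$.
Hence \emph{an assumption lets integral algorithms beat $1-1/e$ exactly when it lets fractional algorithms do so}.
The assumption may concern the graph, the weights, the arrival order, an input distribution or side information.
Some polynomial loss is necessary: there are classes whose fractional ratio is at least $\Gamma+\gamma$ and whose integral ratio is $\Gamma+O(\gamma^{3/2})$ (Appendix~\ref{app:hardness}).
Appendix~\ref{app:extensions} gives two applications.
One of them covers all $(k,d)$-bounded graphs with $k/d$ bounded below by any positive constant.

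Our third result answers the question of~\cite{FLWZ25} combinatorially for every class of unweighted graphs that is closed under subgraphs (Theorem~\ref{thm:classes}).
If $k$ is the largest degree of a regular graph in the class, then the optimal ratio lies between
\[
\Gamma+\Omega(1/k^2)\qquad\text{and}\qquad\Gamma+O(1/k).
\]
If there is no largest degree, the optimal ratio is exactly $\Gamma$.
The lower bound is achieved by \Ranking.
It applies to planar graphs, to every proper minor-closed class, to graphs of bounded arboricity, and even to some classes of unbounded average degree.
Regular graphs are thus among the easiest inputs when given in full, and yet their subgraphs are the only obstruction.

These results locate the barrier, but they do not give the optimal ratio of any particular class.
The exponents in our upper and lower bounds do not match, and our constants are small.

\paragraph{OCS with Ranking.}
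The two techniques are weak on opposite kinds of instances.
Rounding loses value when some fractional values are large, and by~\eqref{eq:intro} large edge probabilities are a gain for \Ranking.
So either \Ranking already beats $\Gamma$, or its edge probabilities form a fractional matching of value at least $\Gamma\cdot\opt$ with almost all its mass on tiny entries.
In the second case we move this fractional matching slightly towards the better fractional algorithm.
A step of size $\eta$ gains $\eta\gamma$.
We show how to round the result with a loss of about $\eta^2$, even though the better algorithm may use large values.

\subsection{Other Related Works}

Lossless online rounding is known for specially structured fractional matchings~\cite{BNW23}.
Nearly lossless rounding is known when all values are small~\cite{CW18,CPW19,BSVW24}, and the last stage of our algorithm is a variant of the \textsc{Marking} algorithm of~\cite{CW18}.
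Edgewise guarantees for general fractional matchings appear in~\cite{NSW25,HLRV26}.

Feige~\cite{Fei19} studied the additive lower-order term in the guarantee of \Ranking.
Xu~\cite{Xu26} examined what the gain-sharing analysis of \Ranking can certify on degree-bounded and regular graphs.
For reusable servers with usage duration $d$, Cheng~\cite{Che26} proved a ratio of $\Gamma+\Omega(1/d^2)$, a bonus of the same order as ours.
Feng, Tang, Wang and Wu~\cite{FTWW26} studied convex bipartite graphs, a class that is not closed under subgraphs.
In AdWords with general bids, integrality does push the optimal ratio below $1-1/e$~\cite{PZ26}.

\section{Preliminaries}

An \emph{instance} consists of a bipartite graph $G(S\cup R,E)$, a weight $w_s>0$ for each server, and an arrival order of the requests.
All three are fixed independently of the algorithm's coins.
The instance is \emph{unweighted} if all weights equal $1$.
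We write $N(\cdot)$ for neighborhoods, $d(\cdot)$ for degrees, and $r'<r$ if $r'$ arrives before $r$.
The weight of a matching is the total weight of its servers.
We let $\alg$ be the weight of the algorithm's matching and $\opt>0$ the maximum weight of a matching.

A \emph{fractional matching} is a vector $x\in[0,1]^E$ whose entries sum to at most $1$ at each vertex.
We set $x_{sr}=0$ on non-edges.
Its value is $w(x)=\sum_{s,r}w_sx_{sr}$, which is at most $\opt$.
A \emph{fractional online algorithm} fixes the entries at $r$ when $r$ arrives.
The edge probabilities of any randomized online algorithm define such an algorithm.

\begin{definition}[Optimal Ratios]
For a class $\C$ of instances, let $\rho(\C)$ be the supremum, over randomized integral online algorithms, of $\inf_{\C}\E[\alg]/\opt$.
Define $\rho_f(\C)$ in the same way for fractional algorithms.
\end{definition}

We always have $\Gamma\le\rho(\C)\le\rho_f(\C)$.
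We will use the following form of the Chernoff bound, in the style of Panconesi and Srinivasan~\cite{PS97}.

\begin{lemma}\label{lem:tail}
Let $I_1,\dots,I_m$ be $0/1$ random variables with $\Pr[I_j=1\text{ for all }j\in J]\le\prod_{j\in J}q_j$ for every set $J$.
Let $a_j\in[0,\beta]$ and $\sum_ja_jq_j\le\mu\le1$.
Then for $t\in(0,1]$,
\[
\Pr\Big[\sum_ja_jI_j>\mu+t\Big]\le e^{-t^2/(4\beta)}.
\]
\end{lemma}
\begin{proof}
Let $\theta=t/(2\beta)$, so that $\theta a_j\le1/2$.
The product $\prod_j\big(1+(e^{\theta a_j}-1)I_j\big)$ has nonnegative coefficients as a polynomial in the $I_j$.
Hence
\[
\E\big[e^{\theta\sum_ja_jI_j}\big]\le\prod_j\big(1+(e^{\theta a_j}-1)q_j\big)\le\exp\Big(\sum_jq_j(\theta a_j+\theta^2a_j^2)\Big)\le e^{\theta\mu+\theta^2\beta}.
\]
Markov's inequality gives the bound $e^{-\theta t+\theta^2\beta}=e^{-t^2/(4\beta)}$.
\end{proof}

\section{Lower Bound for the Competitive Ratio of Ranking}\label{sec:ranking}

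We use the vertex-weighted form of \Ranking~\cite{AGKM11}, given as Algorithm~\ref{alg:ranking}.
Bids are distinct and positive with probability one, and we ignore null events.

\begin{algorithm}[htb]
\caption{Ranking}\label{alg:ranking}
\For{each server $s\in S$}{draw $y_s$ uniformly from $[0,1]$ and set the bid $b_s=w_s(1-e^{y_s-1})$\;}
\For{each request $r\in R$}{match $r$ to its unmatched neighbor with the highest bid, if there is one\;}
\end{algorithm}

Let $p_{sr}$ be the probability that $s$ \emph{wins} $r$, meaning that the two are matched.
Fix a maximum-weight matching $M^*$.
Let $w_r^*$ be the weight of the partner of $r$ in $M^*$, or $0$ if $r$ has no partner, and set
\[
\omega_{sr}=\frac{w_s^2}{\max\{w_s,w^*_r\}}\le w_s .
\]
On unweighted instances $\omega_{sr}=1$, so the next theorem contains~\eqref{eq:intro}.

\begin{theorem}\label{thm:ranking}
On every instance, \textnormal{\Ranking} satisfies
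\[
\E[\alg]\ge\Gamma\cdot\opt+\frac1{750}\sum_{(s,r)\in E}\omega_{sr}\,p_{sr}^3 .
\]
\end{theorem}

\begin{corollary}\label{cor:thin}
If \textnormal{\Ranking} has $\E[\alg]=(\Gamma+a)\opt$, then $\sum_{s,r}w_s\,p_{sr}^2\le39\sqrt a\cdot\opt$.
\end{corollary}
\begin{proof}
We have $\sum_{s,r}\max\{w_s,w_r^*\}\,p_{sr}\le w(p)+\sum_rw_r^*\le2\opt$.
By Cauchy--Schwarz and Theorem~\ref{thm:ranking},
\[
\Big(\sum_{s,r}w_sp_{sr}^2\Big)^2\le\Big(\sum_{s,r}\omega_{sr}p_{sr}^3\Big)\Big(\sum_{s,r}\max\{w_s,w_r^*\}\,p_{sr}\Big)\le1500\,a\cdot\opt^2.\qedhere
\]
\end{proof}

\subsection{Properties of Ranking}

Let $u_r$ be the winning bid at $r$, or $0$ if $r$ stays unmatched.
Let $u_r^{-s}$ be the same quantity in the run without server $s$, where all other bids are unchanged.
The first lemma is standard.

\begin{lemma}\label{lem:runs}
Fix the bids and a server $s$.
\begin{enumerate}
\item At all times, every server that is unmatched in the run without $s$ is unmatched in the full run. In particular $u_r\ge u_r^{-s}$.
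\item The two runs make the same decisions until $s$ is matched, and $s$ wins the first $r\in N(s)$ with $b_s>u_r^{-s}$, if there is one.
\item Deleting a server or a request does not increase the number of matched pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that two runs face the same request with sets of unmatched servers $A\subseteq A'$.
If the server chosen from $A'$ belongs to $A$, then it is also chosen from $A$.
So the inclusion persists, which proves the first statement.
The second is immediate.
For the third, a request matched in the run without $s$ has $u_r\ge u_r^{-s}>0$, so it is matched in the full run.
A run that skips a request keeps a superset of the unmatched servers from then on.
\end{proof}

The bid $b_s$ has density $1/(w_s-b)$ on $[0,\Gamma w_s]$.
This density lies between $1/w_s$ and $e/w_s$, which gives the following estimates.

\begin{lemma}\label{lem:density}
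Let $c$ be a real number and let $J$ be a set with $\Pr[b_s\in J]=\pi$.
Then
\[
\E\big[(b_s-c)^2\,\mathbf 1_{b_s\in J}\big]\ge\frac{w_s^2\pi^3}{12e^2}.
\]
If $J\subseteq[c,\infty)$, then also $\E\big[(b_s-c)\,\mathbf 1_{b_s\in J}\big]\ge w_s\pi^2/(2e)$.
\end{lemma}
\begin{proof}
Consider all measures of mass $\pi$ and density at most $e/w_s$.
Each integral is smallest when the density equals $e/w_s$ on an interval of length $\pi w_s/e$.
The interval is centered at $c$ in the first case and starts at $c$ in the second.
\end{proof}

\subsection{Surplus of a Request}

Following~\cite{DJK13}, when $s$ wins $r$ we credit $u_r=b_s$ to $r$ and $g_s=w_s-b_s$ to $s$.
An unmatched server has $g_s=0$.
Then $\alg=\sum_sg_s+\sum_ru_r$.

Fix a request $r$.
If it has a partner $o$ in $M^*$, call the run without $o$ the \emph{reference run} and define
\[
v=u_r^{-o},\qquad\sigma_r=\E[g_o+u_r]-\Gamma w_o .
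\]
If it has no partner, set $v=0$ and $\sigma_r=\E[u_r]$, and regard $r$ as unmatched in the reference run.
In both cases $u_r\ge v$.
Summing over the requests gives
\begin{equation}\label{eq:sum}
\E[\alg]\ge\Gamma\cdot\opt+\sum_r\sigma_r .
\end{equation}

The usual analysis shows that the \emph{surplus} $\sigma_r$ is nonnegative.
We need to keep two terms that it discards.
Suppose that $r$ has a partner $o$, and let $\ell$ be the minimum of $\Gamma w_o$ and all $u_{r'}^{-o}$ with $r'\in N(o)$, $r'<r$.
Neither $\ell$ nor $v$ depends on $b_o$.
By Lemma~\ref{lem:runs}, server $o$ is matched whenever $b_o>\min\{\ell,v\}$.
Its credit $w_o-b_o$ is the reciprocal of the density of $b_o$.
So, given the other bids, its expected credit is at least $\Gamma w_o-\min\{\ell,v\}$.
Therefore
\begin{equation}\label{eq:surplus}
\sigma_r\ge\E\big[(v-\ell)^+\big]+\E[u_r-v].
\end{equation}

We split the probability $p_{sr}$ into two parts.
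Let $q_s$ be the probability that $s$ wins $r$ in the reference run.
Let $D_s$ be the event that $s$ wins $r$ in the full run but not in the reference run.
Then $p_{sr}\le q_s+\Pr[D_s]$.
The next two lemmas bound the two parts.

\begin{lemma}\label{lem:different}
We have $\sigma_r\ge\frac1{2e}\sum_sw_s\Pr[D_s]^2$.
\end{lemma}
\begin{proof}
We claim that $v\le u_r^{-s}<b_s=u_r$ on $D_s$.
Only the first inequality needs proof.
It is clear if $r$ has no partner or if $s=o$.

Otherwise, consider the moment when $r$ arrives.
The servers available in the reference run are available in the full run, where $s$ is the highest bidder at $r$.
Since $s$ does not win in the reference run, it is unavailable there.
So $v$ is at most the highest bid among the other available neighbors of $r$ in the full run, taken as $0$ if there are none.
That value is $u_r^{-s}$, because $s$ was not matched before $r$.
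This proves the claim.

Now fix all bids except $b_s$, which fixes $u_r^{-s}$.
Apply the second part of Lemma~\ref{lem:density} with $c=u_r^{-s}$, and average using Jensen's inequality.
We obtain $\E[(u_r-v)\mathbf 1_{D_s}]\ge w_s\Pr[D_s]^2/(2e)$.
The events $D_s$ are disjoint, and $\sigma_r\ge\E[u_r-v]$ by~\eqref{eq:surplus} or by definition.
The lemma follows.
\end{proof}

\begin{lemma}\label{lem:same}
We have $\sigma_r\ge\frac1{24e^2}\sum_s\omega_{sr}\,q_s^3$.
\end{lemma}
\begin{proof}
If $r$ has no partner, all $q_s$ vanish.
So let $o$ be its partner.
When $v<b_o<\ell$, server $o$ wins $r$ and $u_r-v=b_o-v$.
The density of $b_o$ is at least $1/w_o$ on this range, so~\eqref{eq:surplus} gives
\begin{equation}\label{eq:twosided}
\sigma_r\ge\E\left[(v-\ell)^++\frac{((\ell-v)^+)^2}{2w_o}\right].
\end{equation}

Consider the event that a server $s$ wins $r$ in the reference run.
On this event $v=b_s\le w_s$.
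Hence the expression inside~\eqref{eq:twosided} is at least $(b_s-\ell)^2/(2\max\{w_s,w_o\})$.
Moreover, $s$ is not matched before $r$ in the reference run.
By Lemma~\ref{lem:runs}, the earlier winning bids of that run equal those of the run without both $o$ and $s$.
So on this event $\ell$ equals a quantity that does not depend on $b_s$.

Fix all bids except $b_s$, apply the first part of Lemma~\ref{lem:density} with $c$ equal to this quantity, and average using Jensen's inequality.
The event contributes at least $\omega_{sr}q_s^3/(24e^2)$ to~\eqref{eq:twosided}.
These events are disjoint for different $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ranking}]
We have $p_{sr}^3\le4q_s^3+4\Pr[D_s]^2$ and $\omega_{sr}\le w_s$.
Lemmas~\ref{lem:different} and~\ref{lem:same} give
\[
\sum_s\omega_{sr}p_{sr}^3\le(96e^2+8e)\,\sigma_r\le750\,\sigma_r .
\]
Substitute this into~\eqref{eq:sum}.
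\end{proof}

\section{OCS-based Algorithm}\label{sec:ocs}

In this section we prove the main theorem.

\begin{theorem}\label{thm:transfer}
There is an absolute constant $c>0$ with the following property.
For every $\gamma\in(0,1/e]$ and every fractional online algorithm $\F$, there is a randomized integral online algorithm such that, on every instance,
\begin{equation}\label{eq:transfer}
\E[\alg]-\Gamma\cdot\opt\ \ge\ c\,\gamma^{19}\Big(\E[w(z)]-\big(\Gamma+\tfrac78\gamma\big)\opt\Big),
\end{equation}
where $z$ is the output of $\F$.
Apart from running $\F$, it uses $\mathrm{poly}(1/\gamma)$ arithmetic operations per vertex and edge.
\end{theorem}

\begin{corollary}\label{cor:transfer}
For every class $\C$ of instances, $\rho(\C)-\Gamma\ge\frac c8\,(\rho_f(\C)-\Gamma)^{20}$.
In particular, $\rho(\C)>1-1/e$ if and only if $\rho_f(\C)>1-1/e$.
\end{corollary}

The corollary follows by taking $\gamma=\rho_f(\C)-\Gamma$, when this is positive, and letting the ratio of $\F$ approach $\rho_f(\C)$.
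Inequality~\eqref{eq:transfer} is linear, so it also holds in expectation over any distribution of instances.
The algorithm $\F$ may use any side information that is independent of our coins.

Our tool is a rounding scheme for a combination of two fractional matchings $x$ and $z$ that are both revealed online (Algorithm~\ref{alg:ocs}).
It is nearly lossless on the small entries of $x$ and on all entries of $z$.
The scheme reserves a random $\eta$-fraction of the servers for $z$.
Reserved servers are rare, so they seldom compete for a request.
The remaining servers and requests follow $x$, scaled up to make up for the requests that were taken.
Because the entries used from $x$ are small, the scaled solution is almost feasible.

\begin{algorithm}[htb]
\caption{Rounding a Combination of Two Fractional Matchings}\label{alg:ocs}
\textbf{Input:} $\eta\in(0,1/4]$, $\kappa\in(0,1/8]$, and online fractional matchings $x,z$; let $\delta=\kappa^4/32$\;
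independently for each server $s$, \emph{reserve} $s$ with probability $\eta$ and draw $\xi_s$ uniformly from $[0,1)$\;
all servers are \emph{unmarked}, and all values $h_{sr},\bar h_{sr}$ are $0$ unless set below\;
\For{each request $r\in R$}{
  a reserved server $s$ \emph{claims} $r$ if $\sum_{r'<r}z_{sr'}\le\xi_s<\sum_{r'\le r}z_{sr'}$\;
  \lIf{$r$ is claimed}{match $r$ to any server that claims it and go to the next request}
  for each unreserved $s\in N(r)$ with $x_{sr}\le\delta$, set $h_{sr}=(1-3\kappa)x_{sr}/f_{sr}$, where $f_{sr}=\prod_{s'\ne s}(1-\eta z_{s'r})$\;
  for each $s\in N(r)$, set $\bar h_{sr}=h_{sr}$ if both $\sum_{s'}h_{s'r}$ and $\sum_{r'\le r}h_{sr'}$ are at most $1-\kappa$\;
  for each $s\in N(r)$, let $L_s=\sum_{r'<r}\bar h_{sr'}$ and $\pi_s=\bar h_{sr}/(1-L_s)$\;
  let $W$ be the sum of $\pi_s$ over the unmarked neighbors $s$ of $r$\;
  \eIf{$W\le1$}
   {select at most one unmarked neighbor, $s$ with probability $\pi_s$; mark it and match it to $r$\;}
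   {mark each unmarked neighbor $s$ independently with probability $\pi_s$\;}
}
\end{algorithm}

The output is a matching.
A reserved server claims at most one request, and an unreserved server is matched only at the moment it becomes marked.
The following technical lemma is proved at the end of the section.

\begin{lemma}\label{lem:rounding}
For fixed $x$ and $z$, Algorithm~\ref{alg:ocs} matches each edge $(s,r)$ with probability at least
\[
\eta(1-\eta)\,z_{sr}+(1-\eta-6\kappa)\,x_{sr}\,\mathbf 1_{x_{sr}\le\delta}.
\]
\end{lemma}

\subsection{The Competitive Ratio}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Set
\[
\eta=\frac\gamma2,\qquad\kappa=\frac{\gamma^2}{56},\qquad\delta=\frac{\kappa^4}{32},\qquad m=\Big\lceil\frac1{\delta\kappa}\Big\rceil,\qquad\lambda=\frac{\gamma^2\delta^2}{12800}.
\]
With probability $1-\lambda$, our algorithm runs \Ranking.
With probability $\lambda$, it simulates $\F$ and $m$ independent copies of \Ranking, and it runs Algorithm~\ref{alg:ocs}.
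There $z$ is the output of $\F$, and $x$ is the average of the indicator vectors of the $m$ simulated matchings.
Both are revealed online and are independent of the coins of Algorithm~\ref{alg:ocs}.

Fix an instance and scale the weights so that $\opt=1$.
Let $\Gamma+a$ be the expected value of \Ranking, so that $a\ge0$.
Let $\Delta=\E[w(z)]-\Gamma$.
We have $\E[x_{sr}]=p_{sr}$ and $\E[x_{sr}^2]\le p_{sr}^2+p_{sr}/m$.
By Corollary~\ref{cor:thin}, the large entries of $x$ have expected value
\[
\E\sum_{s,r}w_sx_{sr}\mathbf 1_{x_{sr}>\delta}\le\frac1\delta\sum_{s,r}w_s\E[x_{sr}^2]\le\frac{39\sqrt a}\delta+\kappa .
\]
Recall that $w(x),w(z)\le1$ and $\E[w(x)]\ge\Gamma$.
By Lemma~\ref{lem:rounding}, the expected value of the second branch is at least
\[
\eta(\Gamma+\Delta)-\eta^2+(1-\eta)\Gamma-7\kappa-\frac{39\sqrt a}\delta
=\Gamma+\frac{\gamma\Delta}2-\frac{3\gamma^2}8-\frac{39\sqrt a}\delta .
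\]
Since $\lambda\le1/2$, the two branches together give
\[
\E[\alg]-\Gamma\ge\frac a2-\frac{39\lambda\sqrt a}\delta+\lambda\Big(\frac{\gamma\Delta}2-\frac{3\gamma^2}8\Big).
\]
For every $a\ge0$, the first two terms sum to at least $-\frac12(39\lambda/\delta)^2\ge-800\lambda^2/\delta^2=-\lambda\gamma^2/16$.
Hence
\[
\E[\alg]-\Gamma\ge\frac{\lambda\gamma}2\Big(\Delta-\frac78\gamma\Big).
\]
By our choice of parameters, $\lambda\gamma/2=c\gamma^{19}$ for an absolute constant $c>0$.
\end{proof}

\subsection{Proof of the Technical Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rounding}]
Fix an edge $(s,r)$.
We bound separately the probability that it is matched with $s$ reserved and with $s$ unreserved.

\paragraph{Reserved servers.}
Each server $s'$ claims $r$ with probability $\eta z_{s'r}$, independently of the other servers.
Since $\sum_{s'}z_{s'r}\le1$,
\begin{equation}\label{eq:free}
f_{sr}\ge\prod_{s'}(1-\eta z_{s'r})\ge1-\eta .
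\end{equation}
So $s$ is the only server to claim $r$ with probability $\eta z_{sr}f_{sr}\ge\eta(1-\eta)z_{sr}$.
This is the first term of the lemma.

\paragraph{Scaling.}
Now assume $x_{sr}\le\delta$.
For any server $s'$ and request $r'$, let
\[
a_{s'r'}=(1-3\kappa)\,x_{s'r'}\mathbf 1_{x_{s'r'}\le\delta}\,/f_{s'r'} .
\]
By~\eqref{eq:free}, $a_{s'r'}\le2\delta\le\kappa$.
We have $h_{s'r'}=a_{s'r'}$ if $s'$ is unreserved and $r'$ is unclaimed, and $h_{s'r'}=0$ otherwise.
Let $B$ be the event that $s$ is unreserved and $r$ is unclaimed.
Then $\Pr[B]=(1-\eta)f_{sr}$, so
\[
\E[h_{sr}]=(1-\eta)(1-3\kappa)x_{sr}.
\]
We show that, given $B$, each of the two tests in the definition of $\bar h_{sr}$ fails with probability at most $\kappa$.

Consider the test at $r$.
Given $B$, the servers $s'\ne s$ are unreserved independently, with probabilities $q_{s'}=(1-\eta)/(1-\eta z_{s'r})$.
By~\eqref{eq:free},
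\[
\sum_{s'\ne s}a_{s'r}\,q_{s'}\le(1-3\kappa)\sum_{s'\ne s}x_{s'r}\cdot\frac{1-\eta}{\prod_{s''}(1-\eta z_{s''r})}\le1-3\kappa .
\]
Since $h_{sr}\le\kappa$, the test fails only if $\sum_{s'\ne s}h_{s'r}>1-2\kappa$.
By Lemma~\ref{lem:tail}, this has probability at most $e^{-\kappa^2/(8\delta)}\le\kappa$.

Consider the test at $s$.
A server claims at most one request.
So for every set $Q$ of requests earlier than $r$,
\[
\Pr[B\text{ and no request of }Q\text{ is claimed}]
=(1-\eta)\prod_{s'\ne s}\Big(1-\eta z_{s'r}-\eta\sum_{r'\in Q}z_{s'r'}\Big)
\le\Pr[B]\prod_{r'\in Q}f_{sr'} .
\]
Thus, given $B$, Lemma~\ref{lem:tail} applies to the indicators that the requests $r'<r$ are unclaimed, with $q_{r'}=f_{sr'}$.
We have $\sum_{r'<r}a_{sr'}f_{sr'}\le1-3\kappa$.
As before, the test fails with probability at most $\kappa$.
Altogether,
\begin{equation}\label{eq:kept}
\E[\bar h_{sr}]\ge(1-\eta)(1-3\kappa)(1-2\kappa)\,x_{sr}.
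\end{equation}

\paragraph{Marking.}
Condition on the reserved servers and on all $\xi_{s'}$.
This fixes $\bar h$.
Its entries are at most $2\delta$, and they sum to at most $1-\kappa$ at each vertex.
Hence $\pi_{s'}\le2\delta/\kappa\le\kappa/2$ for every server $s'$ at every request.

Consider one request and any set $A$ of currently unmarked servers.
In either branch of the algorithm, all of them stay unmarked with probability at most $\prod_{s'\in A}(1-\pi_{s'})$, with equality if $|A|=1$.
Also $(1-L_{s'})(1-\pi_{s'})$ is the next value of $1-L_{s'}$.
By induction, when $r$ arrives, every set $A$ of servers satisfies
\begin{equation}\label{eq:unmarked}
\Pr[\text{all servers of }A\text{ are unmarked}]\le\prod_{s'\in A}(1-L_{s'}),
\end{equation}
with equality if $|A|=1$.
So the marking stage matches $(s,r)$ with probability
\[
\pi_s(1-L_s)\Pr[W\le1\mid s\text{ unmarked}]=\bar h_{sr}\Pr[W\le1\mid s\text{ unmarked}].
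\]

Given that $s$ is unmarked, \eqref{eq:unmarked} still holds for all sets $A$ that avoid $s$.
Moreover, $\sum_{s'\ne s}\pi_{s'}(1-L_{s'})\le1-\kappa$ and $\pi_s\le\kappa/2$.
Lemma~\ref{lem:tail} with $t=\kappa/2$ and $\beta=2\delta/\kappa$ gives
\[
\Pr[W>1\mid s\text{ unmarked}]\le e^{-\kappa^3/(32\delta)}=e^{-1/\kappa}\le\kappa .
\]
Together with~\eqref{eq:kept}, the marking stage matches $(s,r)$ with probability at least
\[
(1-\eta)(1-3\kappa)(1-2\kappa)(1-\kappa)\,x_{sr}\ge(1-\eta-6\kappa)\,x_{sr}.\qedhere
\]
\end{proof}

\section{Characterizing Subgraph-closed Classes}\label{sec:classes}

In this section all instances are unweighted, and a class of graphs stands for its members in all arrival orders.
Let $\reg(G)$ be the largest $k$ such that $G$ has a nonempty $k$-regular subgraph.

\begin{theorem}\label{thm:classes}
There are absolute constants $c_1,c_2>0$ with the following property.
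Let $\C$ be a class of bipartite graphs that is closed under subgraphs and contains a graph with an edge.
Let $k=\sup_{G\in\C}\reg(G)$.
Then
\[
\Gamma+\frac{c_1}{k^2}\le\rho(\C)\le\rho_f(\C)\le\Gamma+\frac{c_2}k,
\]
where $1/\infty=0$.
The lower bound is achieved by \textnormal{\Ranking}.
\end{theorem}

If a graph is $d$-degenerate, then $\reg(G)\le d$.
So the theorem covers all classes of bounded degeneracy.
It covers more, since there are $n$-vertex bipartite graphs of average degree $\Omega(\log\log n)$ with no $3$-regular subgraph~\cite{PRS95}.

\subsection{Ranking on Graphs without Dense Regular Subgraphs}

We use the following theorem of Chakraborti, Janzer, Methuku and Montgomery.

\begin{theorem}[\cite{CJMM24}]\label{thm:cjmm}
There is a constant $c_0>0$ such that every graph with maximum degree at most $K$ and minimum degree at least $K/4$ has a $j$-regular subgraph for some $j\ge c_0K$.
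\end{theorem}

That $j$ tends to infinity with $K$ already follows from~\cite{PRS95}.
This weaker fact suffices for the qualitative form of Theorem~\ref{thm:classes}.

\begin{lemma}\label{lem:lower}
If $\reg(G)\le k$, then in every arrival order \textnormal{\Ranking} has $\E[\alg]\ge(\Gamma+\Omega(1/k^2))\opt$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:runs}, we may delete all vertices outside a maximum matching.
So assume $|S|=|R|=\opt=n$.
Let $\E[\alg]=(\Gamma+a)n$ and $K=\lfloor k/c_0\rfloor+1$.
Suppose for a contradiction that $a<1/(6000K^2)$.

By Theorem~\ref{thm:ranking}, the edges with $p_{sr}>1/K$ have total probability at most $K^2\sum_{s,r}p_{sr}^3\le750K^2an\le n/8$.
The other edges therefore have total probability at least $(\Gamma-1/8)n\ge n/2$.
On these edges the vector $Kp$ has entries at most $1$, and its entries sum to at most $K$ at each vertex.
In a bipartite graph these constraints define an integral polytope.
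Hence $G$ has a subgraph with maximum degree at most $K$ and at least $Kn/2$ edges.

Repeatedly delete vertices of degree less than $K/4$ from this subgraph.
There are $2n$ vertices, so fewer than $Kn/2$ edges are removed.
A nonempty subgraph with all degrees in $[K/4,K]$ remains.
Theorem~\ref{thm:cjmm} now gives $\reg(G)\ge c_0K>k$, a contradiction.
\end{proof}

\subsection{Hard Instance for General \texorpdfstring{$k$}{k}}

We simulate the random triangular instance of~\cite{KVV90} inside an arbitrary regular graph.

\begin{lemma}\label{lem:upper}
Let $H$ be a $k$-regular bipartite graph.
On the subgraphs of $H$, every fractional online algorithm has competitive ratio at most $(\Gamma+20/k)/(1-e^{-k/7})$.
\end{lemma}
\begin{proof}
Let $H$ have $n$ servers and hence $n$ requests.
Make each server \emph{active} independently with probability $1/10$.
Each active server $s$ \emph{retires} at an independent exponential time of rate $1$.
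If at least $k/2$ of its neighbors in $H$ have not yet arrived at that time, then $s$ picks one of these uniformly at random.
The picked request arrives at once.
It is adjacent to those of its neighbors in $H$ that are active and did not retire earlier, including $s$.
This defines a random subgraph of $H$ with an arrival order.

\paragraph{The optimum.}
The picks form a matching.
Fix an active server $s$ and the retirement times, and let $X$ be the number of its neighbors picked before it retires.
Go through the earlier servers in order, revealing at its turn whether each one is active.
Given the past, server $s'$ picks a neighbor of $s$ with probability at most $\frac1{10}\cdot\frac2k|N_H(s)\cap N_H(s')|$.
These bounds sum to at most $k/5$, so $\E[2^X]\le e^{k/5}$.
Hence $\Pr[X>k/2]\le e^{k/5}2^{-k/2}\le e^{-k/7}$, and
\[
\E[\opt]\ge\frac n{10}\big(1-e^{-k/7}\big).
\]

\paragraph{The algorithm.}
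By averaging, we may assume that the fractional algorithm is deterministic.
Let $U(t)$ be the total unused capacity of the active servers that have not retired by time $t$, and let $u(t)=\E[U(t)]$.
Given the past, each of these servers retires at rate $1$.
A retirement lowers $U$ by at most one plus the unused capacity that the retiring server had just before it.
The expected number of these servers is $\frac n{10}e^{-t}$.
Thus $u'(t)\ge-u(t)-\frac n{10}e^{-t}$ and $u(0)=\frac n{10}$, which gives
\[
u(t)\ge\frac n{10}(1-t)e^{-t}.
\]

Given the past, a server $s$ retires and picks a given request $r$ at rate at most $2/k$.
The neighborhood of $r$ does not depend on which server picked it, so neither does the algorithm's allocation of $r$.
That allocation sums to at most $1$.
Summing over the requests, mass is assigned to retiring servers at rate at most $2n/k$.
So unused capacity retires at rate at least $U(t)-2n/k$, and it can never be used afterwards.
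Therefore the algorithm's expected value is at most
\[
\frac n{10}-\int_0^1\Big(u(t)-\frac{2n}k\Big)\,dt\le\frac n{10}\Big(1-\frac1e+\frac{20}k\Big).
\]
Dividing by the bound on $\E[\opt]$ proves the lemma.
\end{proof}

Theorem~\ref{thm:classes} follows from Lemmas~\ref{lem:lower} and~\ref{lem:upper}.

\section{Conclusion}

We showed that integral algorithms can beat $1-1/e$ on a class of instances exactly when fractional algorithms can.
For classes of unweighted graphs closed under subgraphs, we identified regular graphs of large degree as the only obstruction.
Several questions remain.
The best exponent in Corollary~\ref{cor:transfer} lies between $3/2$ and $20$, and the best advantage in Theorem~\ref{thm:classes} lies between $1/k^2$ and $1/k$.
For classes closed only under induced subgraphs, our reduction applies, but we have no combinatorial description of when the barrier can be broken.
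Finally, our method needs an integral algorithm that already achieves $1-1/e$, so it does not apply to edge-weighted matching with free disposal.

\appendix

\section{Hardness for Randomized Algorithms}\label{app:hardness}

We show that Corollary~\ref{cor:transfer} cannot hold with an exponent below $3/2$.
The construction combines the triangular instance of~\cite{KVV90} with a random regrouping of servers, as in~\cite{CW18}.

\begin{theorem}\label{thm:gap}
For every integer $m\ge2$ there is a class $\C$ of unweighted instances with
\[
\rho_f(\C)\ge\Gamma+\frac1{6m^2}\qquad\text{and}\qquad\rho(\C)\le\Gamma+\frac3{m^3}.
\]
\end{theorem}
\begin{proof}
Let $q=1/m$, let $n$ be a large multiple of $m$, and take $N=\lfloor ne^{1-q}\rfloor$ servers.
Asymptotic notation refers to $n\to\infty$.
In one \emph{step} on a set of servers, a request adjacent to the whole set arrives, and then a uniformly random server is removed from the set.
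Phase~1 consists of $N-n$ steps on the set of all servers.
In Phase~2, the $n$ remaining servers are split uniformly at random into groups of size $m$, and each group in turn undergoes $m$ steps.
Let $\C$ be the set of outcomes.
Each outcome has $\opt=N$.
Note that $h=\sum_{j=n+1}^N1/j$ satisfies $h\le1-q$ and $h\to1-q$.

\paragraph{Fractional algorithms.}
Split each request of Phase~1 equally among its neighbors, and do the same with the first request of each group.
No server receives more than $h+q\le1$, and the value is $N-n+nq$.
The ratio tends to $1-(1-q)e^{q-1}\ge\Gamma+q^2/(2e)$.
So it exceeds $\Gamma+q^2/6$ for large $n$.

\paragraph{Integral algorithms.}
It suffices to consider a deterministic algorithm that matches every request it can.
Indeed, any algorithm can be simulated by such an algorithm whose set of matched servers is always at least as large.

Track the fraction of the remaining servers that are unmatched during Phase~1.
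While it is positive, a step on $j$ servers first lowers it by $1/j$.
The removal then changes it by at most $1/n$, with mean zero.
By Azuma's inequality, the fraction ends at $q+o(1)$ with probability $1-o(1)$.
Hence the number $J$ of unmatched servers in a given group converges in distribution to $\mathrm{Bin}(m,q)$.

Condition on $J=j$, and let $L$ be the number of servers of the group that are never matched.
After the $i$-th request of the group is processed, at least $j-i-L$ of its remaining servers are unmatched.
The server removed next is uniform among at most $m$ servers.
So $\E[L]\ge\frac1m\sum_{i=1}^{j-1}(j-i-\E[L])$, which gives
\[
\E[L]\ge\frac1{m+j}\binom j2\ge q(1-qj)\binom j2 .
\]
For $J\sim\mathrm{Bin}(m,q)$ we have $\E\binom J2=\frac{1-q}2$ and $\E\big[J\binom J2\big]=3\,\E\binom J3+2\,\E\binom J2\le\frac32$.
So each of the $nq$ groups leaves at least $q/2-2q^2-o(1)$ servers unmatched in expectation.
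Using $e^{-q}\le1-q+q^2/2$, we get
\[
\E[\alg]\le N-n\big(1-q+q^2/2-2q^3\big)+o(n)\le N-ne^{-q}+2nq^3+o(n).
\]
This is at most $(\Gamma+3q^3)N$ for large $n$.
\end{proof}

The same instances show that the exponent in Theorem~\ref{thm:ranking} is optimal.
All outcomes are isomorphic, so \Ranking exceeds $\Gamma N$ by at most $3q^3N$ on each of them.
By symmetry, each of the $n$ edges at the first requests of the groups has $p_{sr}=q\Pr[J\ge1]\ge q/2$.
Hence $\sum_{s,r}p_{sr}^\theta\ge n(q/2)^\theta$, which is not $O(q^3N)$ for any fixed $\theta<3$.

\section{Extensions to Other Restricted Inputs}\label{app:extensions}

We illustrate Theorem~\ref{thm:transfer} on two assumptions that Theorem~\ref{thm:classes} does not cover.

\subsection{A Weaker Degree Condition}

In a $(d,d)$-bounded graph, every server $s$ has $\sum_{r\in N(s)}1/d(r)\ge1$.
Any positive lower bound on this sum is enough to beat $1-1/e$.
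This includes all $(k,d)$-bounded graphs with $k\ge\alpha d$, for which Cohen and Peng~\cite{CP23} gave fractional algorithms.

\begin{corollary}
Let $\alpha\in(0,1]$.
Consider the unweighted instances in which every non-isolated server $s$ has $\sum_{r\in N(s)}1/d(r)\ge\alpha$.
They admit an integral algorithm with competitive ratio $\Gamma+\Omega(\alpha^{40})$.
\end{corollary}
\begin{proof}
We describe a fractional algorithm.
Split each server into a lower part of capacity $\alpha$ and an upper part of capacity $1-\alpha$.
The \emph{level} of a server is $\alpha$ plus the load of its upper part.
A request $r$ first gives $1/d(r)$ to the lower part of each neighbor, or less if that part fills up.
It pours the rest into the upper parts of its neighbors of lowest level, until it is used up or all these levels equal $1$.

Credit the server $e^{\alpha-1}$ per unit placed in its lower part, and $e^{y-1}$ per unit poured at level $y$.
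Credit the remainder of each unit to the request.
By assumption, every non-isolated server fills its lower part.
If it ends at level $\theta$, its credit is $\alpha e^{\alpha-1}+e^{\theta-1}-e^{\alpha-1}$.
Each of its neighbors has credit at least $1-e^{\theta-1}$.
So the two endpoints of any edge have total credit at least $1-(1-\alpha)e^{\alpha-1}\ge\Gamma+\alpha^2/(2e)$.
Summing over a maximum matching shows that the fractional algorithm has this competitive ratio.
Now apply Theorem~\ref{thm:transfer} with $\gamma=\alpha^2/(2e)$.
\end{proof}

\subsection{Arrivals in Batches}

Suppose that the requests arrive in $K$ batches, each revealed at once.
Feng and Niazadeh~\cite{FN21} gave a fractional algorithm for vertex-weighted matching in this model with competitive ratio $1-(1-1/K)^K=\Gamma+\Omega(1/K)$.
We let it allocate each batch and then feed the requests of the batch to our algorithm one by one.
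Theorem~\ref{thm:transfer} gives the following.

\begin{corollary}
For every $K$, vertex-weighted matching with $K$ batches and unit capacities admits an integral algorithm with competitive ratio $\Gamma+\Omega(K^{-20})$.
\end{corollary}

\end{document}
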